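\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathcal{F}}
\begin{document}

\title{A MONOTONICITY FORMULA AND THE SINGULARITIES OF NONCONVEX IMMERSED PLANE CURVES CONTRACTING BY A POWER OF CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Huisken's monotonicity formula to closed immersed plane curves moving with speed $\frac1\alpha|k|^{\alpha-1}k$, for every $\alpha>0$. No convexity, embeddedness or symmetry is assumed. We deduce that the tangent flow at every point is self-similar and unique, and that type-two blow-up is modelled on the translating solution; for $\alpha>1$ these consequences assume finitely many inflection points. For $0<\alpha\le1$, which includes the affine curve shortening flow, we obtain a dichotomy. Either the curve becomes convex and shrinks to a point self-similarly, or all tangent flows are unions of lines and the curve converges, near its points of maximal curvature and along all times, to the translating solution.
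\end{abstract}

\section{Introduction.}

Let $\gamma_0$ be a closed immersed plane curve, possibly with self-intersections and inflection points. Given $\alpha>0$, consider curves $\gamma_t=X(\cdot,t)$, $X:S^1\times[0,T)\to\R^2$, moving by
\begin{equation}\tag{$\bigstar$}
\langle X_t,\N\rangle=\frac1\alpha k^\alpha .
\end{equation}
Here $\e(\theta)=(\cos\theta,\sin\theta)$ is the unit tangent, $\N(\theta)=(-\sin\theta,\cos\theta)$, and $k=\theta_s$ is the signed curvature. The powers $y^\alpha$ and $y^{1/\alpha}$ are extended to $y<0$ as odd functions, so the motion does not depend on the orientation.

For $\alpha\ne1$ the equation is not uniformly parabolic at inflection points. By a \emph{solution} we mean a family which, locally in time, has a regular parametrization $X(\varphi,t)$ with $X$, $X_\varphi$, $X_{\varphi\varphi}$ and $X_t$ continuous. For $t>0$ it is smooth wherever $k\neq0$, by parabolic regularity. Such solutions are constructed by regularizing the speed; see \cite[Chapter 8]{CZ}, \cite{HW} and \cite{ACL}, where this is carried out for embedded curves. Our results hold for every solution in this class. We assume that $T<\infty$ and that the curvature is unbounded as $t\to T$. When $\alpha>1$, and only then, we also assume:
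\begin{equation}\tag{F}
\text{the set }\{k\ne0\}\subset\gamma_0\text{ has finitely many components.}
\end{equation}
This holds for analytic and for generic initial curves. The monotonicity formula does not use it.

Put
\[
v=k^\alpha,\qquad p=1+\frac1\alpha,\qquad M(t)=\max_{\gamma_t}|v|,\qquad \lambda(t)=[p(T-t)]^{1/(1+\alpha)} .
\]
On a piece where $k>0$, the function $v(\theta,t)$ satisfies
\begin{equation}\tag{$\clubsuit$}
v_t=v^p(v_{\theta\theta}+v).
\end{equation}
The blow-up is of \textbf{type one} if $(T-t)M(t)^p$ is bounded, and of \textbf{type two} otherwise. What is known about it depends on the setting.

\begin{itemize}
\item $\alpha=1$. Huisken's monotonicity formula \cite{Hu} shows that tangent flows are self-similar, and the closed ones are the curves of Abresch and Langer \cite{AL}. Angenent \cite{A2} and Altschuler \cite{Al} found the Grim Reaper as a limit of type-two blow-up along suitable sequences. See also \cite{AV} and the recent no-hair theorem \cite{ASS}.
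\item $\alpha\ne1$, convex curves. The embedded case is due to Andrews \cite{An1,An2}, and immersed curves with $\alpha>1$ were studied in \cite{PT}. For $\alpha<1$, Lin, Poon and Tsai \cite{LPT} proved that type-one blow-up leads to a homothetic solution. They obtained the translating solution for type-two blow-up when the initial curvature is even and has a single maximum.
\item $\alpha\neq1$, embedded curves. After the work in \cite{AST} and \cite{CZ}, Andrews, Chen and Luo \cite{ACL} and Huang and Wang \cite{HW} proved that such curves become convex.
\end{itemize}

When $\alpha\ne1$ and the curve is neither convex nor embedded, the Lyapunov functionals for $(\clubsuit)$ and the chord-arc estimates are both unavailable, and to our knowledge no analogue of Huisken's formula was known. We supply one. Fix $P\in\R^2$ and rescale by
\[
\Gamma_\tau=(\gamma_t-P)/\lambda(t),\qquad \tau=-\log\lambda(t).
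\]
For $Y\in\R^2$ and an angle $\theta$, let $h=-\langle Y,\N(\theta)\rangle$ and $q=\langle Y,\e(\theta)\rangle$. The curves $\Gamma_\tau$ move with normal speed $k^\alpha-h$, where $k$ is now their own curvature. Curves with $k^\alpha=h$ are called \textbf{self-similar}. Define
\begin{align}
\rho(Y,\theta)&=\Big(1+\frac{1-\alpha}{2\alpha}\,|Y|^2\,|h|^{\frac1\alpha-1}\Big)_+^{\frac1{\alpha-1}},\label{rho}\\
L(Y,\theta)&=\frac12\int_0^\pi\rho(Y,\theta+\psi)\sin\psi\,d\psi .\label{L}
\end{align}
For $\alpha>1$ we set $\rho=0$ where $h=0$. For $\alpha=1$ we take the limiting value $\rho=L=e^{-|Y|^2/2}$. Theorem \ref{mono} states that
\begin{equation}\label{MF}
\frac{d}{d\tau}\int_{\Gamma_\tau}L\,ds=-\int_{\Gamma_\tau}\rho\,(k-h^{1/\alpha})(k^\alpha-h)\,ds\le0 .
\end{equation}
For $\alpha=1$ this is Huisken's formula. For other powers the weight also depends on the tangent direction.

We then prove three results on singularities. For every $\alpha>0$ and every $P$, the curves $\Gamma_\tau$ converge to a \textbf{unique self-similar limit} (Theorem \ref{unique}). Every sequence of times along which $(T-t)M^p\to\infty$ produces the \textbf{translating solution} (Theorem \ref{transl}). For $\alpha\le1$ these combine into the dichotomy stated in the abstract (Theorem \ref{dich}). In particular, the convergence theorems of \cite{LPT} extend to curves without convexity or symmetry. The case $\alpha=1$ is included because the proofs cover it, but our concern is $\alpha\ne1$.

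The idea of building a Lyapunov functional from the stationary ODE is due to Zelenyak \cite{Ze} and Matano \cite{Ma}; see \cite{FGR} for the circle and \cite{LF} for fully nonlinear equations. Mikayelyan \cite{Mi} used it to rederive Huisken's formula for curves. The transform (\ref{L}) is the one in the Crofton formula. We also borrow the reflection argument of Chen and Matano \cite{CM}, Angenent's comparison with translating solutions \cite{A2}, and the integrals of $v^{1-p}$ used in \cite{FM} and \cite{LPT}.

\section{Some basic estimates on convex arcs.}

Where $k\neq0$ we have, following the normal motion,
\begin{equation}\label{ev}
v_t=|k|^{\alpha-1}(v_{ss}+k^2v),\qquad \partial_t\,ds=-\tfrac1\alpha kv\,ds .
\end{equation}
Hence $M'\le M^{p+1}$ almost everywhere. Since $M$ is unbounded, this gives
\begin{equation}\label{low}
M(t)\ge\lambda(t)^{-\alpha}.
\end{equation}
We use the Sturmian theorem of \cite{A1} in the following form. Consider a solution, not identically zero at any time, of a linear uniformly parabolic equation in one variable with smooth coefficients, which is periodic or nonzero on the lateral boundary. At positive times its number of zeros is finite and nonincreasing, and it drops whenever there is a multiple zero.

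For embedded curves and $\alpha<1$, most of the first lemma is in \cite[Section 8.2]{CZ}. An extinction inequality similar to the one below appears in \cite{HW}.

\begin{lemma}\label{arcs}
(\emph{convex arcs}) There is $t_0<T$ such that one of the following holds on $[t_0,T)$.

(a) The curvature never vanishes.

(b) The set $\{k\ne0\}$ has finitely many components, and each meets every time slice in one open arc. Orient such an arc so that $k>0$, and let $D_t=(\theta^-(t),\theta^+(t))$ be the range of its tangent angle. Then $D_t$ is nonincreasing, $\theta^\pm$ are continuous, and $v(\theta,t)$, extended by zero, is continuous on $\R\times[t_0,T)$.
\end{lemma}

\begin{proof}
If $k$ has no zero at some time, (a) follows from the minimum principle. So assume that it has a zero at every time, and call the components of $\{k(\cdot,t)\ne0\}$ arcs.

Let $U$ be a component of $\{k\ne0\}$ in $S^1\times[t_1,t_2]$ which reaches $t=t_2$, say with $k>0$. The maximum principle for $e^{-Ct}v$ shows that $U$ reaches $t=t_1$. Also, $U$ contains only one arc at time $t_2$. Otherwise a simple path in $U$ joining two such arcs would enclose a region with $v\ge c>0$ on its parabolic boundary. Then $v\geq c$ in that region by (\ref{ev}), and the two arcs would coincide. Hence the number of arcs is nonincreasing.

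This number is finite for $t>0$. For $\alpha>1$ use (F), and for $\alpha=1$ apply the Sturmian theorem to $k$. For $\alpha<1$, fix $0<t_1<t_2$, let $\ell$ bound the length of $\gamma_t$, and let $U_t$ be the slices of $U$. With $\Psi_\eta(k)=\int_0^k(y^\alpha-\eta)_+dy$ for $\eta>0$, (\ref{ev}) gives
\[
\alpha\frac d{dt}\int_{U_t}\Psi_\eta\,ds\le-\int_{U_t\cap\{v>\eta\}}v_s^2\,ds+C\int_{U_t}v^p\,ds
\le-\frac1\ell\big(\sup_{U_t}v-\eta\big)_+^2+C\int_{U_t}v^p\,ds .
\]
Letting $\eta\to0$, we find that $y=\int_{U_t}v^p\,ds$ satisfies $y'\le-cy^{2/p}+Cy$ in the integrated sense. Since $2/p<1$ and $y(t_2)>0$, we get $y(t_1)\ge\delta$ with $\delta>0$ independent of $U$. So there are finitely many such $U$.

Choose $t_0>0$ after which the number of arcs is constant. By counting, each component of $\{k\ne0\}\cap\{t\geq t_0\}$ meets each slice in exactly one arc. The set $\{(\theta,t):\theta\in D_t\}$ is relatively open. Moreover $v\to0$ at its boundary, because $k$ vanishes on the boundary of the component.

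To see that $D_t$ decreases, let $g$ be smooth and nondecreasing, with $g=0$ on $[0,1]$ and $g=1$ on $[2,\infty)$. Put $b_\eta(v)=\int_v^\infty y^{-p}g(y/\eta)\,dy$. For $t_1<t_2$ and $0\le\zeta\in C_c^\infty(D_{t_2})$, $(\clubsuit)$ and two integrations by parts give
\[
\frac d{dt}\int b_\eta(v)\zeta\,d\theta=-\int g(v/\eta)(v_{\theta\theta}+v)\zeta\,d\theta\ge-\int v\,(|\zeta''|+\zeta)\,d\theta .
\]
Integrating over $[t_1,t_2]$ and letting $\eta\to0$ shows that $\int v(\cdot,t_1)^{1-p}\zeta\,d\theta<\infty$. So $v(\cdot,t_1)>0$ almost everywhere on $D_{t_2}$. As $D_{t_1}$ is an interval, it contains $D_{t_2}$.

Openness now gives the right continuity of $\theta^\pm$. A jump from the left at $t_1$ would make $v\to0$ as $t\uparrow t_1$ on an interval of angles contained in $D_t$. This is impossible, since $\int_{D_t} v^{-1/\alpha}d\theta\le\ell$.
\end{proof}

In case (a) we regard the whole curve as one arc, with $D_t=\R$ and $v$ periodic. In case (b) we call the limits $\theta^\pm(T)$ the \emph{end angles} and put $D=(\theta^-(T),\theta^+(T))$. In case (a) we put $D=\R$. The support function $H=-\langle X-P,\N(\theta)\rangle$ of an arc satisfies
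\begin{equation}\label{H}
H_t=-v/\alpha,\qquad H_\theta=\langle X-P,\e(\theta)\rangle,\qquad H_{\theta\theta}+H=v^{-1/\alpha}.
\end{equation}
By Lemma \ref{arcs}, $\int|k|\,ds$ is bounded for $t\ge t_0$. Integrating the tangential divergence of $Y/\sqrt{R^2+|Y|^2}$ then gives, for the discs $B_R=\{|Y|<R\}$,
\begin{equation}\label{len}
\operatorname{length}(\Gamma_\tau\cap B_R)\le CR .
\end{equation}

\begin{lemma}\label{refl}
(\emph{reflection}) Let $\theta_0\in D$, and in case (b) assume that $\theta_0$ is not the midpoint of $D$. Then neither $v_\theta(\theta_0,t)$ nor $H_\theta(\theta_0,t)$ takes both signs for $t$ close to $T$.
\end{lemma}

\begin{proof}
The function $d(\xi,t)=v(\theta_0+\xi,t)-v(\theta_0-\xi,t)$ solves a linear parabolic equation where both terms are positive. In case (a) it is periodic. If it vanishes identically at some time, then $v_\theta(\theta_0,t)=0$ from then on.

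In case (b), say $\theta_0$ is nearer to $\theta^+(T)$, and consider $|\xi|\le\theta^+(t)-\theta_0$. For $t$ close to $T$, exactly one of the two terms vanishes at each end of this interval, so $d\ne0$ there. By continuity, the Sturmian theorem applies locally in time on a slightly smaller fixed interval.

The zero $\xi=0$ is multiple exactly when $v_\theta(\theta_0,t)=0$. Apart from the case $d\equiv0$, this therefore happens only finitely often near $T$. Finally, $H_\theta(\theta_0,t)$ is eventually monotone by (\ref{H}).
\end{proof}

Write $W(\theta_0)=(\theta_0-\frac\pi2,\theta_0+\frac\pi2)$. A continuous function $w$ is \emph{trigonometrically convex} if $w''+w\ge0$ in distributions. Equivalently, on intervals of length less than $\pi$ it lies below the sinusoid $A\cos(\theta-\theta_0)$ with the same end values. Equivalently again, on each $W(\theta_0)$ the quotient $w/\cos(\theta-\theta_0)$ is a convex function of $\tan(\theta-\theta_0)$.

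\begin{lemma}\label{comp}
(\emph{limit profiles}) Fix an arc. Let $t_j\to T$ and $M_j\to\infty$, and suppose that the functions $w_j=v(\cdot,t_j)/M_j$ are uniformly bounded. Then a subsequence converges uniformly on $\R$ to a continuous trigonometrically convex function.
\end{lemma}

\begin{proof}
Call $\theta_0$ admissible if neither end of $W=W(\theta_0)$ is an end angle. Fix such a $\theta_0$ and let $z=v/\cos(\theta-\theta_0)$ on $W$. Where $z>0$,
\begin{equation}\label{z}
z_t=v^p\big(z_{\theta\theta}-2\tan(\theta-\theta_0)\,z_\theta\big).
\end{equation}
There is $t_*$ such that each end of $W$ either lies in $D_t$ for all $t$, or lies outside $\overline{D_t}$ for all $t\ge t_*$. Near an end of the first kind, $z$ tends to infinity, and $z(\cdot,t_*)$ is monotone. Near an end of the second kind, $z=0$. So there is $A_0>0$ such that $\{z(\cdot,t_*)<A\}$ is an interval for all $A>A_0$.

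We claim that $\{z(\cdot,t_1)<A\}$ is an interval for all $t_1>t_*$ and $A>A_0$. Consider a component of $\{z<A\}$ in $W\times[t_*,t_1]$. If it contains a zero of $z$, that zero is joined within $\{z=0\}$ to an end of the second kind, and hence to $t=t_*$. If it does not, it stays away from the ends of $W$, and it reaches $t=t_*$ by the minimum principle for (\ref{z}). Thus $\{z<A\}$ is connected. Any two of its points at time $t_1$ are joined by a simple path in it, and the maximum principle in the enclosed region gives $z<A$ between them. This proves the claim.

Consequently, for every sinusoid $S=A\cos(\theta-\theta_0)$ with $A>0$ and $\theta_0$ admissible,
\begin{equation}\label{int}
\{w_j<S\}\cap W(\theta_0)\ \text{ is an interval for all large }j.
\end{equation}
Suppose that $\theta_j'$ and $\theta_j$ both tend to $\bar\theta$, while $w_j(\theta_j')\to c'$ and $w_j(\theta_j)\to c>c'$. Say $\theta_j'<\theta_j$. Choose $S$ as above with $c'<S(\bar\theta)<c$ and $S(\bar\theta+1)>\sup_j\|w_j\|_\infty$. This contradicts (\ref{int}). So the $w_j$ are equicontinuous. They are periodic or have supports in a fixed bounded set, so a subsequence converges uniformly. Applying (\ref{int}) to sinusoids slightly above a given sinusoidal chord of the limit shows that the limit lies below that chord.
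\end{proof}

Given $t_j\to T$, we may pass to a subsequence so that $M(t_j)$ is attained on one fixed arc, at angles tending to some $\theta_*$, and so that $v(\cdot,t_j)/M(t_j)\to w$ uniformly. We call $w$ a \emph{profile}.

The convex function $w/\cos(\theta-\theta_*)$ of $\xi=\tan(\theta-\theta_*)$ is at most $\sqrt{1+\xi^2}$, with equality at $\xi=0$. So its minimum is at $\xi=0$, which means that
\begin{equation}\label{cos}
w(\theta)\ge\cos(\theta-\theta_*)\quad\text{on }W(\theta_*).
\end{equation}
In particular $W(\theta_*)\subset D$. If equality holds throughout (\ref{cos}), we call the profile \emph{thin}. Otherwise the convex function grows at least linearly on one side, so $w>0$ at one end of $W(\theta_*)$. Then $w>0$ on a closed interval of length greater than $\pi$, and we call the profile \emph{thick}.

\begin{lemma}\label{almost}
(\emph{the maximum decreases slowly at most}) Let $f=M^{-p}$. For each $\varepsilon>0$ there is $t_\varepsilon<T$ such that
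\[
f(t')\le(1+\varepsilon)f(t)+\varepsilon(t'-t)\qquad\text{for }t_\varepsilon\le t\le t'<T.
\]
\end{lemma}

\begin{proof}
Suppose this fails for $t=t_j\to T$, and pass to a profile. Let $\kappa>1$ and $0<\delta<1$. On $|\theta-\theta_*|\le\pi/2\kappa$, the function $B(t)\cos\kappa(\theta-\theta_*)$ is a subsolution of $(\clubsuit)$ if $B'=-(\kappa^2-1)B^{p+1}$. Take $B(t_j)=(1-\delta)M(t_j)$. For large $j$ this function lies below $v$ at time $t_j$ by (\ref{cos}), and hence at all later times. Therefore
\[
f(t')\le(1-\delta)^{-p}f(t_j)+p(\kappa^2-1)(t'-t_j).
\]
This is a contradiction when $\delta$ and $\kappa-1$ are small.
\end{proof}

\section{The monotonicity formula.}

We begin with a family of identities. Gradients are taken in $Y$ with $\theta$ fixed.

\begin{lemma}\label{var}
(\emph{first variation}) Let $G$ be an odd continuous function, smooth and positive on $(0,\infty)$, and put
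\[
E=\frac12|Y|^2-\int_1^{|h|}\frac{dy}{G(y)} .
\]
Let $\Phi$ be a smooth function such that $\rho=\Phi(E)/|G(h)|$ has compact support in $\{h\ne0\}$. Define $L$ from this $\rho$ by (\ref{L}), and let $\F(\tau)=\int_{\Gamma_\tau}L\,ds$. Then
\[
\F(\tau_2)-\F(\tau_1)=-\int_{\tau_1}^{\tau_2}\!\!\int_{\Gamma_\tau}\rho\,(k-G(h))(k^\alpha-h)\,ds\,d\tau .
\]
\end{lemma}

\begin{proof}
We have $h_\theta=q$ and $\nabla h\cdot\e=0$. So $\nabla E\cdot\e=q$ and $E_\theta=-q/G(h)$, which gives
\begin{equation}\label{liou}
\nabla\rho\cdot\e+\partial_\theta\big(\rho\,G(h)\big)=0 .
\end{equation}
Both $\rho$ and $L$ are $\pi$-periodic in $\theta$. Two integrations by parts in (\ref{L}) give $L_{\theta\theta}+L=\rho$.

Let $B=\nabla L\cdot\N-\nabla L_\theta\cdot\e$. Since $\e_\theta=\N$ and $\N_\theta=-\e$, (\ref{liou}) yields
\[
B_\theta=-\nabla(L_{\theta\theta}+L)\cdot\e=\partial_\theta(\rho\,G(h)).
\]
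Thus $B-\rho G(h)$ is independent of $\theta$. It also changes sign under $\theta\mapsto\theta+\pi$, so it is zero.

Now consider any smooth family of closed curves with normal speed $V$. Following the normal motion, $\theta_\tau=V_s$ and $\partial_\tau ds=-kV\,ds$. Therefore
\begin{align*}
\frac d{d\tau}\int L\,ds&=\int\big(V\,\nabla L\cdot\N+L_\theta V_s-kVL\big)\,ds\\
&=\int V\big(B-k(L_{\theta\theta}+L)\big)\,ds=-\int\rho\,(k-G(h))\,V\,ds .
\end{align*}
The time integral of this identity involves only $Y$, $Y_\varphi$, $Y_{\varphi\varphi}$ and $Y_\tau$. By mollification it holds whenever these are continuous. Take $V=k^\alpha-h$.
\end{proof}

Put $\beta=1-1/\alpha$. For $G(h)=h^{1/\alpha}$ we get
\begin{equation}\label{E}
E=\frac12|Y|^2+\frac{1-|h|^\beta}{\beta},
\end{equation}
where the last term is $-\log|h|$ if $\alpha=1$. Let $E_*=\infty$ for $\alpha\le1$ and $E_*=1/\beta$ for $\alpha>1$. Since $|h|\le|Y|$, we have $E\geq\frac12$, and the sets $\{E\le c\}$ with $c<E_*$ are compact subsets of $\{h\neq0\}$.

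\begin{theorem}\label{mono}
(\emph{monotonicity formula}) Let $\alpha>0$, and define $\rho$ and $L$ by (\ref{rho}) and (\ref{L}). For every closed immersed solution of $(\bigstar)$ and every $P\in\R^2$, the function $\int_{\Gamma_\tau}L\,ds$ is locally absolutely continuous, and (\ref{MF}) holds for almost every $\tau$.
\end{theorem}

\begin{proof}
Let $\Phi_0(E)=(1-\beta E)_+^{1/\beta-1}$, or $e^{-E}$ if $\alpha=1$. Since $1-\beta E=|h|^\beta-\frac\beta2|Y|^2$, the function $\Phi_0(E)|h|^{-1/\alpha}$ equals (\ref{rho}) where $h\ne0$. Note that $0\le\rho\le1$.

Approximate $\Phi_0$ from below by smooth nonnegative functions that vanish for $E$ near $E_*$ and beyond. Apply Lemma \ref{var} and monotone convergence. It remains to see that the set $\{h=0\}$ contributes nothing to the right side of (\ref{MF}). Along the curve $h_s=kq$, and on this set $q\ne0$ except at the finitely many points where $Y=0$. Hence $k=0$ almost everywhere on it.
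\end{proof}

For $\alpha>1$ the weight (\ref{rho}) has compact support. The next result removes this restriction from the dissipation. Put
\[
\mathcal D_R(\tau)=\int_{\Gamma_\tau\cap B_R}(k-h^{1/\alpha})(k^\alpha-h)\,ds .
\]

\begin{theorem}\label{diss}
(\emph{finite dissipation}) For all $\alpha>0$, $R>0$ and $\tau_0$, we have $\int_{\tau_0}^\infty\mathcal D_R\,d\tau<\infty$.
\end{theorem}

\begin{proof}
For $\alpha\le1$, $\rho$ has a positive lower bound over $B_R$, and Theorem \ref{mono} applies.

Let $\alpha>1$, so that $0<\beta<1$. For $0<\varepsilon\le1$, use Lemma \ref{var} with
\[
G_\varepsilon(y)=y(y^2+\varepsilon^2)^{-\beta/2}.
\]
Take a fixed nonincreasing $\Phi$ which equals $1$ for $E\le\frac12R^2+1/\beta$ and vanishes for large $E$. Let $e_\varepsilon(y)=-\int_1^y1/G_\varepsilon$. Then $e_\varepsilon(0+)=\infty$ and $e_\varepsilon(y)\ge-C(1+y^\beta)$. So the resulting weight $\rho_\varepsilon$ has compact support in $\{h\ne0,\ |Y|\le R_1\}$, with $R_1$ independent of $\varepsilon$.

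We first bound $\F_\varepsilon(\tau_0)$. We have $\rho_\varepsilon\le\chi(|h|)$, where $\chi=\Phi(e_\varepsilon)/G_\varepsilon$ on $(0,R_1]$ and $\chi=0$ elsewhere. Moreover
\[
\int_0^\infty\chi=\int_{e_\varepsilon(R_1)}^\infty\Phi\le C.
\]
The function $h_\psi=-\langle Y,\N(\psi)\rangle$ satisfies $|\partial_sh_\psi|=|\sin(\theta-\psi)|$. It is monotone between consecutive points where the tangent is parallel to $\e(\psi)$. If $n(\psi)$ is the number of these points, then
\[
\F_\varepsilon(\tau_0)\le\frac12\int_0^\pi\!\!\int_{\Gamma_{\tau_0}}\chi(|h_\psi|)\,|\partial_sh_\psi|\,ds\,d\psi\le C\int_0^\pi n(\psi)\,d\psi=C\int_{\Gamma_{\tau_0}}|k|\,ds .
\]

The integrand $\rho_\varepsilon(k-G_\varepsilon(h))(k^\alpha-h)$ is negative only if $k$ lies between $G_\varepsilon(h)$ and $h^{1/\alpha}$. Its absolute value is then at most
\[
|h|\big((1+\varepsilon^2/h^2)^{\beta/2}-1\big)\le\varepsilon^\beta R_1^{1-\beta}.
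\]
On a bounded time interval this error tends to zero with $\varepsilon$. On $\{h\ne0\}\cap B_R$ we have $\rho_\varepsilon\to|h|^{-1/\alpha}\geq R^{-1/\alpha}$, and $\{h=0\}$ contributes nothing to $\mathcal D_R$, as before. Since $\F_\varepsilon\ge0$, Fatou's lemma gives $\int_{\tau_0}^{\tau_1}\mathcal D_R\le C$ with $C$ independent of $\tau_1$.
\end{proof}

\section{Monotonicity implies convergence to a self-similar solution.}

\subsection{Self-similar curves.}

\begin{lemma}\label{ss}
A self-similar curve, parametrized by arclength on $\R$, is of one of two kinds.

(i) It is bounded, and $|h|$ and $|k|$ have positive lower bounds. Its support function is a positive periodic solution of
\begin{equation}\label{ode}
w''+w=w^{-1/\alpha}.
\end{equation}

(ii) It passes through the origin. For $\alpha\le1$ it is a line. For $\alpha>1$ it is a chain of convex loops and straight pieces. Each maximal straight piece, possibly a single point, contains the origin. Each loop turns through more than $\pi$ and is determined by the tangent angles at its ends.
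\end{lemma}

\begin{proof}
Consider a component of $\{h\ne0\}$, oriented so that $h>0$. There the function (\ref{E}) is constant, and $h=w(\theta)$ solves (\ref{ode}). If $E<E_*$, the orbit stays in a compact subset of $\{h\neq0\}$ and we obtain (i). For $\alpha\le1$ the only other possibility is $h\equiv0$.

Let $\alpha>1$ and $E\ge E_*$. Then $w$ rises from $0$ to a maximum $b$ and returns to $0$, over an interval of length
\[
2\int_0^1\Big(1-y^2-\frac2\beta\,b^{\beta-2}(1-y^\beta)\Big)^{-1/2}dy .
\]
This length exceeds $\pi$ and is strictly decreasing in $b$. The loop has finite arclength $\int(w''+w)\,d\theta$, because $w'$ is bounded. It starts with $q\ge0$ and ends with $q\le0$. Loops cannot accumulate, since each turns through more than $\pi$. Outside them $h=k=0$ and $q_s=1$. So every maximal straight piece contains a point with $q=h=0$.
\end{proof}

We need one known fact about (\ref{ode}). For $\alpha\ne1/3$, the minimal period of a nonconstant positive periodic solution is a strictly monotone function of its minimum value. See \cite{An2}, as recalled in \cite[Section 3.3]{LPT}, and \cite{AL} for $\alpha=1$. For $\alpha=1/3$, the solutions are the support functions of the centred ellipses of area $\pi$.

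\subsection{Uniqueness of the tangent flow.}

Let $\mu_\tau$ be the length measure of $\Gamma_\tau$, counted with multiplicity.

\begin{theorem}\label{unique}
(\emph{existence and uniqueness of the self-similar limit}) Let $\alpha>0$ and $P\in\R^2$. As $\tau\to\infty$, the measures $\mu_\tau$ converge weakly. The limit is the length measure of one of the following.

(A) A closed, strictly convex self-similar curve, possibly multiply covered. In this case $\gamma_t$ is strictly convex for $t$ near $T$, and the blow-up is of type one.

(B) Finitely many self-similar curves through the origin, possibly none, counted with multiplicity. For $\alpha\le1$ these are lines.
\end{theorem}

\begin{proof}
\emph{Step 1: good sequences.} Call $\tau_j\to\infty$ \emph{good} if $\mathcal D_R(\tau_j)\to0$ for every $R$, and write $t_j$ for the corresponding original times. By Theorem \ref{diss}, for any $\sigma_j\to\infty$ there is a good sequence with $\tau_j\in[\sigma_j,\sigma_j+1]$.

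For $|h|\le R$ and $\varepsilon>0$ we have
\begin{equation}\label{elem}
|k-h^{1/\alpha}|+(1+|k|)|k^\alpha-h|\le\varepsilon+C_{R,\varepsilon}(k-h^{1/\alpha})(k^\alpha-h).
\end{equation}
For large $|k|$ this follows by comparing growth rates, and for bounded $k$ it follows by compactness. For a test function $\phi$,
\[
\frac d{d\tau}\int\phi\,d\mu_\tau=\int(\nabla\phi\cdot\N-k\phi)(k^\alpha-h)\,d\mu_\tau .
\]
Together with (\ref{len}) and (\ref{elem}), this gives $\mu_{\tau_j}-\mu_{\sigma_j}\to0$ weakly.

Let $\Omega$ be the set of limits of $\mu_\tau$ along sequences $\tau\to\infty$. By (\ref{len}) it is a nonempty compact connected metrizable space. We have just seen that each of its elements is a limit along a good sequence. We shall show that $\Omega$ is countable, so that it is a single point.

\emph{Step 2: limits along a good sequence.} By (\ref{elem}), on $\Gamma_{\tau_j}\cap B_R$ we have
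\begin{equation}\label{good}
\int|k-h^{1/\alpha}|\,ds\to0,\qquad\int|k|^{1+\alpha}ds\le C_R .
\end{equation}
Thus the tangent angles are uniformly H\"older continuous in $s$ on bounded sets. In particular, a curve lying in $B_R$ cannot be arbitrarily short. Parametrize $\Gamma_{\tau_j}$ periodically by arclength, starting from any bounded sequence of base points. A subsequence then converges in $C^1_{\rm loc}(\R)$ to a self-similar curve.

If some such limit is of kind (i), the bound on total absolute curvature forces the lengths of $\Gamma_{\tau_j}$ to be bounded. The whole curve then converges in $C^1$ to a closed convex curve, as in (A).

Otherwise every limit passes through the origin and contributes a definite length to $B_1$. We extract limits successively, from base points whose mutual arclength distances tend to infinity. By (\ref{len}) this process stops. The limit measure is then as in (B), and it contains finitely many loops.

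\emph{Step 3: there are countably many limits of type (B).} By Lemma \ref{ss}, it suffices to show that limit curves pass through the origin in only finitely many directions, as the good sequence varies.

Suppose a limit curve has $Y(0)=0$, with a tangent angle $\theta_*$ that is not an end angle modulo $\pi$. The curvature of $\gamma_t$ vanishes only where the tangent angle is some $\theta^\pm(t)$ modulo $\pi$. So for small $|s|$ and along a subsequence, the approximating curves $Y_j(s)$ lie in one fixed arc. We orient that arc so that $k>0$, and we may take $\theta_*\in D$.

Let $\theta_0\in D$ with $\theta_*<\theta_0<\theta_*+\frac\pi2$. For a small $s_1>0$ we have $\langle Y(s_1),\e(\theta_0)\rangle>0$. The function $\langle Y_j,\e(\theta_0)\rangle$ increases from $s_1$ to the point with tangent angle $\theta_0$. Hence $H_\theta(\theta_0,t_j)>0$ for large $j$. In the same way, $H_\theta(\theta_0,t_j)<0$ for large $j$ if $\theta_0\in D$ and $\theta_*-\frac\pi2<\theta_0<\theta_*$.

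Suppose two such angles on the same arc satisfied $\theta_*<\theta_{**}<\theta_*+\pi$. Then an interval of values $\theta_0$ between them would violate Lemma \ref{refl}. So each arc contributes finitely many directions.

\emph{Step 4: there are at most two limits of type (A).} Suppose $\Gamma_{\tau_j}$ converges to a closed convex curve along a good sequence. Pass to a profile. By (\ref{cos}) and (\ref{good}),
\begin{equation}\label{one}
M(t_j)\le\int_{\gamma_{t_j}}|k|^{1+\alpha}ds\le C\lambda(t_j)^{-\alpha}
\end{equation}
for large $j$, since $|k|^{1+\alpha}ds=|v|\,|d\theta|$.

We claim that case (a) of Lemma \ref{arcs} holds. In case (b) the profile is continuous, nonzero and compactly supported. So for any $\varepsilon>0$ its values lie in $(0,\varepsilon)$ on some closed interval of angles. By (\ref{one}), the corresponding piece of $\Gamma_{\tau_j}$ has $|k|\le C\varepsilon^{1/\alpha}$, and its length is bounded below independently of $j$. But $|h|\ge c>0$ on $\Gamma_{\tau_j}$. For small $\varepsilon$ this contradicts (\ref{good}), and the claim follows.

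Let $w$ and $\tilde w$ be the support functions of two limits of type (A). Along the respective good sequences, $H_\theta/\lambda$ converges to $w'$ and to $\tilde w'$. So $w'\tilde w'\ge0$ everywhere, by Lemma \ref{refl}. Nonconstant solutions of (\ref{ode}) have nondegenerate critical points. Hence, if both are nonconstant, they have the same maximum and minimum points and the same period. For $\alpha\ne1/3$ they then coincide. So there is at most one limit besides the circle.

For $\alpha=1/3$ the flow is invariant under area-preserving linear maps. Two distinct centred ellipses of equal area can be taken by such a map to non-circular ellipses with different axes. The inequality $w'\tilde w'\ge0$ for the transformed flow excludes this. So there is at most one limit.

\emph{Step 5: conclusion.} The set $\Omega$ is countable and connected, so it is a point. If this point is of type (A), then (\ref{one}) holds along every good sequence. Take one with $\tau_j\in[j,j+1]$. Then $f(t_j)\ge c(T-t_j)$, and $T-t_j\geq c(T-t_{j-2})$. Lemma \ref{almost} with small $\varepsilon$ now gives $f(t)\ge c'(T-t)$ for all $t$ near $T$. So the blow-up is of type one.
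\end{proof}

\section{Type-two blow-up.}

\subsection{Convergence to the translating solution.}

The stationary solution $v=\cos(\theta-\theta_*)$ of $(\clubsuit)$ on $W(\theta_*)$ is the curvature profile of a curve that translates in the direction $\N(\theta_*)$. For $\alpha>1$ it describes the curved part of that curve. In the next two lemmas $w$ is a profile along $t_j\to T$, and $M_j=M(t_j)$.

\begin{lemma}\label{thick}
(\emph{thick profiles}) If $w$ is thick, then $T-t_j\le CM_j^{-p}$. Moreover there is a point $P$ such that, for large $j$ and all $t\in[t_j,T)$, the curve $\gamma_t$ contains an arc which turns through more than $\pi$, has length at most $C\lambda(t_j)$, and lies within distance $C\lambda(t_j)$ of $P$.
\end{lemma}

\begin{proof}
We have $v(\cdot,t_j)\ge cM_j$ on a closed interval of length greater than $\pi$. This interval lies in $D_t$ for all $t$. Compare $v$ with the stationary solutions $cM_j\cos(\theta-\theta_0)$ for all $W(\theta_0)$ inside it. We obtain $v\ge c'M_j$ on $I\times[t_j,T)$, where $I=[a,b]$ is slightly smaller and $b-a>\pi$. So the arc $X(I,t)$ has length at most $CM_j^{-1/\alpha}$, which is at most $C\lambda(t_j)$ by (\ref{low}).

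For $\theta\in[a,b-\pi]$, (\ref{H}) gives
\[
0<H(\theta,t)+H(\theta+\pi,t)=\int_0^\pi v(\theta+\psi,t)^{-1/\alpha}\sin\psi\,d\psi\le CM_j^{-1/\alpha}.
\]
Both terms on the left decrease at rate at least $c'M_j/\alpha$. Hence $T-t_j\le CM_j^{-p}$, and each term changes by at most $C\lambda(t_j)$ on $[t_j,T)$. Using two nonparallel directions $\theta$ and the length bound, we see that $X(I,t)$ stays within $C\lambda(t_j)$ of $X(a,t_j)$. So it converges to a point $P$, which has the stated property.
\end{proof}

\begin{lemma}\label{thin}
(\emph{thin profiles}) If $w$ is thin, then $v_j(\theta,\sigma)=v(\theta,t_j+\sigma M_j^{-p})/M_j$ converges to $\cos(\theta-\theta_*)$ smoothly on compact subsets of $W(\theta_*)\times(-\infty,0]$.
\end{lemma}

\begin{proof}
Fix $S>0$. By Lemma \ref{almost}, $v_j\le1+o(1)$ for $\sigma\in[-S,0]$. So by Lemma \ref{comp}, for any $\sigma_j\in[-S,0]$, a subsequence of $v_j(\cdot,\sigma_j)$ converges uniformly to a trigonometrically convex function $\tilde w$. For $0\le\zeta\in C_c^\infty(W(\theta_*))$,
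\begin{equation}\label{test}
\alpha\frac d{d\sigma}\int v_j^{-1/\alpha}\zeta\,d\theta=-\int v_j\,(\zeta''+\zeta)\,d\theta .
\end{equation}
Since every $\tilde w$ is trigonometrically convex, the right side is at most $o(1)$, uniformly in $\sigma$. Hence
\[
\liminf_{j\to\infty}\int v_j(\cdot,\sigma_j)^{-1/\alpha}\zeta\,d\theta\ge\int\cos^{-1/\alpha}(\theta-\theta_*)\,\zeta\,d\theta .
\]
As $\zeta$ is arbitrary, $\tilde w\le\cos(\theta-\theta_*)$ on $W(\theta_*)$. A bounded convex function on $\R$ is constant, so $\tilde w=b\cos(\theta-\theta_*)$ there, with $0\le b\le1$.

This applies to every choice of $\sigma_j$. Therefore the right side of (\ref{test}) tends to zero uniformly in $\sigma$, and this forces $b=1$. The convergence is thus uniform on $W(\theta_*)\times[-S,0]$. On compact subsets $(\clubsuit)$ is uniformly parabolic for $v_j$, and interior estimates give smooth convergence.
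\end{proof}

\begin{theorem}\label{transl}
(\emph{convergence of type-two blow-up}) Let $\alpha>0$, and let $t_j\to T$ satisfy $(T-t_j)M(t_j)^p\to\infty$. Let $\theta_j$ be the tangent angle at any point where $|v|=M(t_j)$, with its arc oriented so that $k>0$. Then
\begin{equation}\label{conv}
\frac{v\big(\theta_j+x,\ t_j+\sigma M(t_j)^{-p}\big)}{M(t_j)}\longrightarrow\cos x
\end{equation}
smoothly on compact subsets of $(-\frac\pi2,\frac\pi2)\times(-\infty,0]$. The limit points of $\theta_j$ belong, modulo $2\pi$, to a finite set which does not depend on the sequence.
\end{theorem}

\begin{proof}
By Lemma \ref{thick}, every profile along a subsequence is thin. So Lemma \ref{thin} gives (\ref{conv}). Suppose two limit angles on one arc satisfy $\theta_*<\theta_{**}<\theta_*+\pi$. Then $v_\theta(\theta_0,t)$ takes both signs near $T$ for every $\theta_0\in W(\theta_*)\cap W(\theta_{**})$ between them. This contradicts Lemma \ref{refl}.
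\end{proof}

\subsection{The dichotomy for slow speeds.}

\begin{theorem}\label{dich}
(\emph{classification of singularities for $0<\alpha\le1$}) Let $0<\alpha\le1$, and let $\gamma_t$ be any closed immersed solution of $(\bigstar)$ that becomes singular at time $T$. Exactly one of the following holds.

(I) The curve becomes strictly convex before time $T$ and shrinks to a point $P$. The blow-up is of type one, and $(\gamma_t-P)/\lambda(t)$ converges smoothly to a closed convex self-similar curve.

(II) $(T-t)M(t)^p\to\infty$ as $t\to T$, and (\ref{conv}) holds along every sequence $t_j\to T$. For every $P$, the curves $(\gamma_t-P)/\lambda(t)$ converge, as measures, to a finite sum of lines through the origin. If $P$ is a limit of points of maximal curvature, there are at least two lines, counted with multiplicity.
\end{theorem}

\begin{proof}
Suppose first that some $P$ has a limit of type (A). By Theorem \ref{unique}, the curve becomes convex and the blow-up is of type one. It shrinks to $P$, because $H\to0$ along a good sequence and $H$ is monotone in $t$.

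For a positive periodic type-one solution of $(\clubsuit)$ with $p\ge2$, the function $\lambda^\alpha v$ converges smoothly to a positive solution of (\ref{ode}). This is \cite[Theorem A]{A2} for $p=2$ and the convergence theorem of \cite[Section 3.3]{LPT} for $p>2$; if the rotation index is one, pass to the double cover. Since $H=\frac1\alpha\int_t^Tv$, we obtain (I).

Suppose now that every $P$ has a limit of type (B). Then no profile is thick. Otherwise take $P$ from Lemma \ref{thick} and good times in $[-\log\lambda(t_j),\,1-\log\lambda(t_j)]$. The rescaled curves at these times contain arcs of bounded length, in a fixed disc, which turn through more than $\pi$. This is incompatible with $C^1$ convergence to lines.

Hence Lemma \ref{thin} gives (\ref{conv}) along every sequence. At a point of maximal curvature this implies $v_t=o(M^{p+1})$. So the locally Lipschitz function $f=M^{-p}$ has $f'\to0$. As $f\to0$, we get $f(t)=o(T-t)$, which is the first assertion of (II).

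It remains to count the lines. Let $P_j\to P$ be points of maximal curvature at times $t_j\to T$. Use Lemma \ref{var} with $G(h)=h^{1/\alpha}$ and a compactly supported $\Phi\ge0$ with $\Phi(1)>0$. Let $\F_{Q,T'}(t)$ be the resulting functional when the rescaling is centred at the point $Q$ and the time $T'$. It is nonincreasing in $t<T'$ and continuous in $(Q,T')$. Every line through the origin gives it the same value $c>0$.

Consider the translating solution whose tip is at the origin at time $0$. At time $-S$ its tip is at distance $S/\alpha$. Near the origin its width is $O(\log S)$ if $\alpha\ge\frac12$, and $O(S^{(1-2\alpha)/(1-\alpha)})$ if $\alpha<\frac12$. In both cases the width is $o(S^{1/(1+\alpha)})$. So after division by $(pS)^{1/(1+\alpha)}$, this convex curve converges in $C^1_{\rm loc}$, as $S\to\infty$, to its axis counted twice.

Given $\varepsilon>0$, (\ref{conv}) therefore yields $S$ such that
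\[
\F_{P_j,t_j}\big(t_j-SM(t_j)^{-p}\big)\ge2c-\varepsilon
\]
for large $j$. By monotonicity and continuity, $\F_{P,T}(t)\ge2c$ for all $t<T$. Along a good sequence $\F_{P,T}\to nc$, where $n$ is the number of lines. Thus $n\ge2$.
\end{proof}

\begin{remark}
A curve of rotation index zero, such as a figure eight, can never become convex, so it always falls under (II). For the affine curve shortening flow, $\alpha=1/3$, the theorem says that an immersed curve either shrinks to a possibly multiply covered ellipse, or develops a translating parabola at its points of maximal curvature.
\end{remark}

\subsection{Remaining questions.}

We have determined the shape of type-two blow-up but not its rate, which was asked for in \cite{LPT}. For $\alpha>1$ we do not know whether (F) can be dropped from Theorems \ref{unique} and \ref{transl}, nor whether nonconvex curves can have type-two blow-up in that range.

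\end{document}
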